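\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\oU}{\omega^{\mathrm U}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\pv}{p.v.}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{A quantum no-hair theorem for linearized gravity\\
in cosmological vacuum spacetimes}
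\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The late-time behaviour of quantized linearized gravity is determined on vacuum
spacetimes that settle down, without any symmetry, to de Sitter space or to a
linearly stable Kerr--de Sitter black hole. In the representation of any Hadamard
state, quasifree or not, the gauge-invariant Weyl operators converge weakly to
functions of commuting self-adjoint operators, which represent the final mass and
angular momentum. All other information about the state is lost: the radiative
degrees of freedom approach a universal quasifree Hadamard state, in which each
horizon radiates at its Hawking temperature. The geometric hypotheses hold for all
small perturbations of slowly rotating black holes, and near every point of a
smooth future conformal infinity. In the latter case the limit is the unique
de Sitter invariant Hadamard state.
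\end{abstract}

\section{Introduction}

An observer in a vacuum spacetime with cosmological constant $\Lambda>0$ is
expected to see the geometry forget its initial data, except for the mass and
angular momentum of a black hole if one is present. This is now a theorem near
de Sitter space~\cite{Friedrich} and near the slowly rotating Kerr--de Sitter black
holes~\cite{HV}. Since the work of Hawking, Unruh and
Gibbons~\cite{Hawking,Unruh,GH} it has been expected that quantum fields also
forget their initial state, and end in a universal state fixed by the horizons. For
the gravitational field, this expectation is the reason for computing primordial
tensor fluctuations, or the emission of gravitons by a black hole, in one preferred
state. We prove it for linearized gravity on the dynamical spacetimes that the
classical theorems produce.

Our framework is that of Fewster and Hunt~\cite{FH}, who constructed the algebra of
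gauge-invariant observables on any globally hyperbolic cosmological vacuum
spacetime. They left the study of its Hadamard states to later work, with the
dispute over a de Sitter invariant vacuum~\cite{HMM,MTW} as their main motivation.
Hadamard states have since been constructed on spacetimes with compact Cauchy
surfaces~\cite{Gerard} and on asymptotically flat spacetimes~\cite{GMW}; see
also~\cite{GWdS} for de Sitter space. The closest predecessor of our result is due
to Morrison~\cite{Morrison}. On exact de Sitter space he gave an invariant graviton
two-point function, and showed that the states in its Hilbert space approach it at
late times.

More is known for other fields. Fredenhagen and Haag~\cite{FredHaag} derived the
Hawking effect for a scalar field from the Hadamard condition, and the approach of
all correlation functions to the Unruh state is argued in~\cite{Universality}.
Theorems for scalar and Dirac fields outside a collapsing star are proved
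in~\cite{Bachelot,Haefner,Drouot}. Relaxation of scalar Hadamard states on exactly
stationary backgrounds is proved in~\cite{Hollands,HWZ}. Unruh states have been
constructed for scalar fields on Kerr--de Sitter~\cite{Klein} and for Teukolsky
fields on Kerr~\cite{HK}. We know of no earlier theorem on the late-time limit of
graviton states on a black hole spacetime, or on a background without symmetry.

Our result, Theorem~\ref{thm:main}, is as follows. Let $g$ be a vacuum metric that
converges exponentially to a linearly stable de Sitter or Kerr--de Sitter metric
$g_0$, in a region extending slightly across the horizons. Each test tensor $f$
that is divergence-free for $g_0$ can be translated to a late time $\tau$ and
corrected to a test tensor $f_\tau$ that is divergence-free for $g$. In the GNS
representation of any Hadamard state for $g$, the Weyl operators then obey
\[
W(f_\tau)\longrightarrow \exp\Big(-\tfrac12\oU_2(f,f)\Big)
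\exp\Big(i\sum_{l=1}^d\pr{f}{\gamma_l}B_l\Big)\qquad(\tau\to\infty)
\]
in the weak operator topology. Here $\oU$ is a quasifree Hadamard state that
depends only on $g_0$, the $\gamma_l$ are the perturbations of the mass and angular
momentum, and the $B_l$ are commuting self-adjoint operators. The only hair of a
quantum state is therefore a classical probability distribution for the parameters
of the black hole, and in the de Sitter case, where $d=0$, there is none.
Theorem~\ref{thm:thermal} shows that $\oU$ has the Hawking spectrum at each horizon.

Four difficulties are specific to gravity. (a)~The two-point function is positive,
and indeed defined, only on divergence-free tensors. (b)~The hyperbolic equation
obtained in de Donder gauge has exponentially growing solutions, even on de Sitter
space~\cite{HV}. (c)~Observables for $g_0$ are not observables for $g$, and the
Killing fields of $g_0$ obstruct a local correction. (d)~The modes $\gamma_l$ do
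not decay. A non-decaying mode is what deprives the massless scalar field of an
invariant state on de Sitter space~\cite{Allen}, so one must explain why the
variance of the mass stays bounded.

We follow~\cite{Hawking,FredHaag} in propagating observables backwards to a time at
which the Hadamard condition can be used. Pseudodifferential operators separate
positive from negative frequencies, as in~\cite{GW}. The new ingredients are a
uniform bound on the backward evolution modulo gauge, obtained by duality from a
purely qualitative stability hypothesis on $g_0$, and a frequency splitting that
intertwines the linearized Einstein operator itself, with no gauge fixing. They
yield a formula for the two-point function in which the state enters only through a
smooth kernel at early times. The term that could grow linearly in time cancels
because mass and angular momentum are measured by smooth conserved charges.

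The theory is linear throughout, so backreaction is not considered. We obtain no
rate of convergence. For rapidly rotating black holes, classical linear stability
is a hypothesis (cf.~\cite{HPV}).

Section~\ref{sec:setting} gives the definitions and states the main theorem. The
corrected test tensors are constructed in section~\ref{sec:killing}, and
section~\ref{sec:classical} contains the classical estimates. The theorem is proved
in section~\ref{sec:quantum} and the limit state is identified in
section~\ref{sec:limit}. Two appendices verify the hypotheses in the examples and
supply an energy estimate.

We use the sign conventions of~\cite{FH} and put $\Lambda=3H^2$. A bar denotes
trace reversal and a star complex conjugation. Test tensors are symmetric
contravariant tensor densities, so that $\pr{f}{\gamma}=\int f^{ab}\gamma_{ab}$ does
not involve the metric; raising of indices and density factors are left implicit.
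Three facts about a continuous linear map $A$ of Fr\'echet spaces will be used.
\begin{itemize}
\item[(F1)] $A$ is onto if preimages of bounded sets under its transpose are
bounded~\cite[\S26]{MV}.
\item[(F2)] If $A$ is onto, compact sets lift to compact sets~\cite[\S26]{MV}. In
particular, bounded sets lift if the target is a closed subspace of a $C^\infty$
space.
\item[(F3)] If $A$ is onto, smooth functions with values in its target lift to
smooth functions~\cite[Prop.~43.9, Thm~44.1]{Treves}.
\end{itemize}

\section{Observables, backgrounds and the main theorem}\label{sec:setting}

\subsection{Observables and Hadamard states}

Let $(M,g)$ be a four-dimensional globally hyperbolic spacetime with
$R_{ab}=\Lambda g_{ab}$. Write $L$ for the linearized Einstein operator and
$Kw=\pounds_wg$. Then $L$ is formally self-adjoint, $LK=0$, $\dv L=0$ and
$\pr{f}{Kw}=-2\pr{\dv f}{w}$. By~\cite[Sec.~2.1]{FH} there is a normally hyperbolic
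operator $P$, commuting with trace reversal, such that
\begin{equation}\label{eq:identities}
2L\gamma=-P\overline\gamma+\overline{K\dv\overline\gamma},\qquad
\dv\overline{Kw}=(\Box+\Lambda)w,\qquad \dv P=(\Box+\Lambda)\dv .
\end{equation}
Let $\FF(M)$ be the space of smooth, compactly supported, divergence-free test
tensors. If $E^\pm$ are the retarded and advanced Green's operators of $P$, then
$G^\pm f=-2E^\pm\overline f$ solves $LG^\pm f=f$ for $f\in\FF(M)$. The Poisson
bracket of~\cite{FH} is $\sigma(f,f')=\pr{f}{(G^--G^+)f'}$.

A \emph{potential} of $f\in\FF(M)$ is a smooth solution of $Lh=f$ whose support
meets the causal future of each compact set compactly. Integration by parts gives
$\pr{u}{h}=\pr{f}{G^+u}=\pr{u}{G^-f}$ for $u\in\FF(M)$. Hence, for any potentials
$h,h'$ of $f,f'$,
\begin{equation}\label{eq:sigma}
\sigma(f,f')=\pr{f}{h'}-\pr{f'}{h}.
\end{equation}
We write $f\sim f'$ if $f-f'=Lh$ with $h$ smooth and compactly supported. The Weyl
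algebra $\WW(M)$ is generated by unitaries $W(f)$, for real $f\in\FF(M)$, with
\[
W(f)W(f')=e^{-i\sigma(f,f')/2}W(f+f'),\qquad W(f)=1\quad\text{if }f\sim0 .
\]
For non-compact Cauchy surfaces, \cite{FH} imposes further relations. We omit them
because they would remove the mass and angular momentum. States on the algebra
of~\cite{FH} pull back to $\WW(M)$, and states restrict to causally convex open
subsets.

Let $\NN^\pm$ be the set of null covectors $\xi$ with $\pm\xi(n)>0$ for
future-directed timelike~$n$.

\begin{dfn}
A state $\omega$ on $\WW(M)$, with GNS vector $\Psi$, is \emph{Hadamard} if
$W(sf)=e^{is\Phi(f)}$ in the GNS representation, with $\Phi(f)$ self-adjoint and
$\Psi$ in its domain, and if the two-point function
\[
\omega_2(f,f')=(\Phi(f^*)\Psi,\Phi(f')\Psi)
\]
is the restriction to $\FF(M)\times\FF(M)$ of a bidistribution $\varpi$ with
$\WF(\varpi)\subset\NN^-\times\NN^+$.
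\end{dfn}

Here $\Phi$ has been extended complex-linearly. Nothing is assumed about higher
correlation functions, and $\varpi$ need not solve any equation. G\'erard's
theorem~\cite[Thm~1.1]{Gerard} states that quasifree Hadamard states exist whenever
$M$ has compact Cauchy surfaces.\footnote{It is formulated with a pair of Hermitian
covariances. The average of the first with the complex conjugate of the second is
a two-point function of the real field.}

\subsection{End states}

An \emph{end state} $g_0$ is either a subextremal Kerr--de Sitter metric, in
coordinates $(t,r,\vartheta,\phi)$ regular at the future event and cosmological
horizons~\cite[Sec.~1.1]{HPV}, or the de Sitter metric
$-dt^2+|dy-Hy\,dt|^2$, with $y\in\RR^3$ and $r=|y|$. Choose a smooth function
$\rho(r)$ that is negative in the exterior region $D$ (the static patch, for
de Sitter), vanishes simply at the horizons and increases beyond them. We scale it
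so that, for $0<c\le2$, $Z_c=\{\rho\le c\}$ is a compact shell or ball in $\RR^3$
extending slightly past the horizons. Put
\[
Z=Z_1,\qquad Z'=Z_2,\qquad N=\RR\times\inte Z,\qquad N'=\RR\times\inte Z' .
\]
The following standard properties hold on $\RR\times Z'$.
\begin{itemize}
\item[(G1)] $dt$ is timelike. Where $\rho>0$, $d\rho$ is timelike and $\rho$
increases to the future.
\item[(G2)] $\partial_t$ and $\partial_\phi$ are Killing fields, and at each point
of $D$ their span contains a timelike vector. The $j$th horizon is a Killing
horizon of $\ell_j=\partial_t+\Omega_j\partial_\phi$ with surface gravity
$\kappa_j>0$.
\item[(G3)] Killing fields on connected open subsets extend globally. The time
translations $(\TT_\tau u)(t,\cdot)=u(t-\tau,\cdot)$ act on them with norm
$O(e^{\lambda|\tau|})$. For de Sitter $\lambda=H$; for Kerr--de Sitter the action
is trivial and $\lambda=0$.
\end{itemize}
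By (G1), each $\RR\times Z_c$ contains its own past, and $N$ and $N'$ are globally
hyperbolic. Moreover $N'$ is a causally convex subset of a vacuum spacetime with
compact Cauchy surfaces: global de Sitter space, or the development of the data on
$S^1\times S^2$ obtained by periodic identification of a Boyer--Lindquist slice of
the maximal extension~\cite{GH,Borthwick}. So $\WW(N')$ has a Hadamard state.

Objects belonging to $g_0$ carry a subscript $0$. Tensors are identified with their
Cartesian components on $\RR\times\RR^3$, and $u=O(e^{at})$ means that $u$ and each
of its derivatives are bounded by multiples of $e^{at}$. Fix a smooth function
$\chi(t)$, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$, and let
$\chi_\tau=\TT_\tau\chi$.

In the black hole case let $X_1,\dots,X_d$ be a real basis of the Killing fields,
so that $d$ is $2$ or $4$. Let $\zeta(r)$ be $0$ near and beyond the event horizon
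and $1$ near and beyond the cosmological horizon. Define
\begin{equation}\label{eq:charges}
k_l=K_0(\zeta X_l),\qquad q_l=L_0(\chi k_l)\in\FF(N).
\end{equation}
Each $k_l$ is a stationary solution with compact spatial support in $D$. Up to
normalization, $\pr{q_l}{\gamma}$ is the Abbott--Deser charge~\cite{AD} of a solution
$\gamma$ associated with $X_l$. The fields $(\chi-1)k_l$ and $\chi k_l$ are advanced
and retarded solutions with source $q_l$, so
\begin{equation}\label{eq:central}
\sigma_0(f,q_l)=-\pr{f}{k_l}=0\qquad(f\in\FF(N)).
\end{equation}
In the de Sitter case we put $d=0$.

\begin{dfn}\label{def:stable}
An end state is \emph{stable} if there are $\alpha>0$ and real stationary solutions
$\gamma_1,\dots,\gamma_d$ with $\pr{q_l}{\gamma_{l'}}=\delta_{ll'}$, such that every
smooth solution of $L_0\gamma=0$ on $[0,\infty)\times Z$ has the form
\[
\gamma=K_0w+\sum_lb_l\gamma_l+O(e^{-\alpha t})
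\]
with $w$ smooth and $b_l$ constant.
\end{dfn}

No estimate is assumed, and no bound on $w$.

\subsection{Dynamical backgrounds}

\begin{dfn}
A cosmological vacuum metric $g$ on $M=(-1,\infty)\times\inte Z'$ \emph{settles down}
to $g_0$ if $g-g_0=O(e^{-\beta t})$ for some $\beta>\lambda$.
\end{dfn}

We move the origin of $t$ forward, once and for all, so that $g-g_0$ is uniformly
small. Then $dt$, and $d\rho$ for $\rho\ge\frac12$, are timelike for $g$, and $M$ is
globally hyperbolic. The next result is assembled in Appendix~\ref{app:examples},
largely from known theorems.

\begin{prp}\label{prp:examples}
(a) De Sitter space and the slowly rotating Kerr--de Sitter black holes are stable.

(b) The development of any smooth vacuum data sufficiently close to
Schwarzschild--de Sitter data contains a causally convex region that settles down
to a slowly rotating black hole.

(c) In a vacuum spacetime with $\Lambda>0$, every point of a smooth future
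conformal infinity is the endpoint of a causally convex region that settles down to
de Sitter space.
\end{prp}

Let $\psi_j=\chi_j-\chi_{j+1}$, which is supported in $[j,j+2]$, and define
\[
\tn{u}_s=\sum_{j\ge0}\|\psi_ju\|_{H^s(\RR^4)},\qquad
M_+=(5,\infty)\times\inte Z\subset M .
\]
For fields on $N$ the sum is taken over all $j\in\mathbb Z$. Sobolev indices are
integers. The spaces $\FF(M)$ and $\FF(M_+)$ refer to $g$, and $\FF(N)$ to $g_0$.

\begin{dfn}
A \emph{dressing} of $f\in\FF(N)$ is a family $f_\tau\in\FF(M_+)$, defined for large
$\tau$, such that $\tn{f_\tau-\TT_\tau f}_s\to0$ as $\tau\to\infty$ for every $s$.
\end{dfn}

\begin{thm}\label{thm:main}
Let $g_0$ be a stable end state. There is a quasifree Hadamard state $\oU$ on
$\WW(N)$, invariant under time translations, such that the following holds for
every $(M,g)$ that settles down to $g_0$.
\begin{itemize}
\item[(i)] Every $f\in\FF(N)$ has a dressing, which may be chosen real if $f$ is real.
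\item[(ii)] In the GNS representation of any Hadamard state $\omega$ on $\WW(M)$
there are commuting self-adjoint operators $B_1,\dots,B_d$ such that, for every
real $f\in\FF(N)$ and every real dressing,
\begin{equation}\label{eq:main}
\lim_{\tau\to\infty}W(f_\tau)=e^{-\oU_2(f,f)/2}
\exp\Big(i\sum_l\pr{f}{\gamma_l}B_l\Big)
\end{equation}
in the weak operator topology.
\item[(iii)] $\Psi$ is in the domain of each $B_l$, and for all dressings
\[
\lim_{\tau\to\infty}\omega_2(f_\tau,f'_\tau)=\oU_2(f,f')
+\sum_{l,l'}\pr{f}{\gamma_l}\pr{f'}{\gamma_{l'}}(B_l\Psi,B_{l'}\Psi).
\]
\end{itemize}
\end{thm}

Thus $\omega$, and every state normal to it, converges to a state
\begin{equation}\label{eq:mixture}
W(f)\longmapsto\oU(W(f))\int_{\RR^d}\exp\Big(i\sum_lb_l\pr{f}{\gamma_l}\Big)d\mu(b),
\end{equation}
where $\mu$ is the joint distribution of the $B_l$. Taking $g=g_0$ and
$f_\tau=\TT_\tau f$ gives a uniqueness theorem in the spirit of Kay and
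Wald~\cite{KW}.

\begin{cor}\label{cor:unique}
If $g_0$ is stable, every Hadamard state on $\WW(N')$ that is invariant under time
translations has the form~\eqref{eq:mixture} on $\WW(N)$, where $\mu$ has finite
second moments.
\end{cor}

Conversely, \eqref{eq:mixture} is a stationary Hadamard state on $\WW(N)$ for every
such $\mu$. From now on $g_0$ is stable and $g$ settles down to it. The case
$g=g_0$ is always included.

\section{The Killing operator and dressed observables}\label{sec:killing}

\subsection{The divergence equation}

The first two lemmas use a duality argument familiar from gluing
constructions~\cite{Delay}. We write $\|\cdot\|_{s,O}$ for the norm on the space
$H^s(O)$ of restrictions to $O$; its dual consists of the elements of $H^{-s}$
supported in the closure of $O$. The Killing fields of a connected set $O$ form a
finite-dimensional space $\kk(O)$, and each is determined by its values on any open
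subset.

\begin{lem}\label{lem:korn}
Let $O$ be a relatively compact connected Lipschitz domain in a Lorentzian manifold.

(a) If $w$ is the restriction to $O$ of a distribution and $Kw\in H^s(O)$, then
$w\in H^{s+1}(O)$ and $\inf_{X\in\kk(O)}\|w-X\|_{s+1,O}\le C\|Kw\|_{s,O}$.

(b) Among smooth fields supported in the closure of $O$, the range of $\dv$ is the
annihilator of $\kk(O)$.
\end{lem}

\begin{proof}
In any signature,
$2\partial_a\partial_bw_c=\partial_a(Kw)_{bc}+\partial_b(Kw)_{ac}-\partial_c(Kw)_{ab}$
up to terms of order at most one in $w$. By the Lions--Ne\v cas lemma, a
distribution on $O$ with gradient in $H^{m-1}(O)$ belongs to $H^m(O)$, for every
integer $m$~\cite[Prop.~2.10]{AG}. Applying it twice shows that $w\in H^m(O)$ with
$m\le s$ implies $w\in H^{m+1}(O)$. This gives the regularity, and by the closed
graph theorem $\|w\|_{s+1,O}\le C(\|Kw\|_{s,O}+\|w\|_{s,O})$. Rellich's theorem
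then gives (a). A bounded set of restricted distributions is bounded in some
$H^s(O)$, so (b) follows from (a) and (F1).
\end{proof}

\begin{lem}\label{lem:projection}
On a connected Lorentzian manifold $U$ there is an operator $V$ with
$\dv V\dv=\dv$, which is the sum of a properly supported pseudodifferential operator
of order $-1$ and a continuous map $\mathcal E'(U)\to C_0^\infty(U)$. Hence
$\Pi=1-V\dv$ projects the test tensors onto $\FF(U)$.
\end{lem}

\begin{proof}
The principal symbol of $K$ is injective, so there is a properly supported $V_1$ of
order $-1$ with $\dv V_1=1-S$ and $S$ smoothing. Let
$\pi v=v-\sum_i\pr{v}{X_i}v_i$, where the $X_i$ form a basis of $\kk(U)$ and the
$v_i$ are dual test fields. The range of $S\pi$ annihilates $\kk(U)$. Exhaust $U$
by connected Lipschitz domains $O$. The dimension of $\kk(O)$ is non-increasing, so
eventually $\kk(O)=\kk(U)$. By Lemma~\ref{lem:korn}(b) and (F3), the kernel of
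$S\pi$ can be lifted through $\dv$, locally in its second variable. A partition of
unity gives $V_2:\mathcal E'\to C_0^\infty$ with $\dv V_2=S\pi$. Then
$V=V_1\pi+V_2$ obeys $\dv V=\pi$, and $\pi\dv=\dv$.
\end{proof}

\subsection{Existence of dressings}

\begin{lem}\label{lem:growth}
Fix $0<c\le1$ and $j_0\ge0$, and let $O_j=(j,j+2)\times\inte Z_c$. For each $s$ there
is a $C$ such that, for all $n\ge j_0$ and all smooth $w$,
\[
\|w\|_{s+1,O_n}\le Ce^{\lambda n}\|w\|_{s+1,O_{j_0}}
+C\sum_{j=j_0}^ne^{\lambda(n-j)}\|Kw\|_{s,O_j}.
\]
\end{lem}

\begin{proof}
First let $g=g_0$. By Lemma~\ref{lem:korn} and translation invariance there are
Killing fields $X^{(j)}$ with $\|w-X^{(j)}\|_{s+1,O_j}\le C\|K_0w\|_{s,O_j}$. This
bounds $X^{(j+1)}-X^{(j)}$ on $O_j\cap O_{j+1}$, and by (G3) on $O_n$ at the cost of
a factor $Ce^{\lambda(n-j)}$. Summing over $j$ gives the claim.

For general $g$, insert
$\|K_0w\|_{s,O_j}\le\|Kw\|_{s,O_j}+Ce^{-\beta j}\|w\|_{s+1,O_j}$. For large $n$ the
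error with $j=n$ can be absorbed on the left. For bounded $n$ the claim follows
from Lemma~\ref{lem:korn} on $\bigcup_{j_0\le j\le n}O_j$. As
$\sum e^{-\beta j}<\infty$, the discrete Gronwall inequality for
$e^{-\lambda n}\|w\|_{s+1,O_n}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Choose $c<1$ with $\supp f\subset\RR\times\inte Z_c$, take $j_0=6$, and fix $s\ge0$.
For some $n_1$, every Killing field of $g$ on $(6,n_1+2)\times\inte Z_c$ extends to
$(6,\infty)\times\inte Z_c$, because the dimensions stabilize. Given a smooth $w$,
Lemma~\ref{lem:korn} provides such a field $X$ with
$\|w-X\|_{1-s,O_6}\le C\sum_{6\le j\le n_1}\|Kw\|_{-s,O_j}$. Since
$\dv_0\TT_\tau f=0$, Lemma~\ref{lem:growth} gives
\[
|\pr{\TT_\tau f}{Kw}|=|\pr{\TT_\tau f}{(K-K_0)(w-X)}|
\le Ce^{-(\beta-\lambda)\tau}\sum_{6\le j\le\tau+C}\|Kw\|_{-s,O_j}.
\]
By the Hahn--Banach theorem there are $e_j\in H^s$, supported in the closures of
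these $O_j$ and of norm at most $Ce^{-(\beta-\lambda)\tau}$, such that
$\TT_\tau f-\sum e_j$ is divergence-free for $g$. Mollify this tensor and apply the
projection $\Pi$ of $M_+$. As the mollification is removed the result converges to
$\TT_\tau f-\sum e_j$ in $H^s$, with supports in a fixed compact set. We obtain
$f_\tau\in\FF(M_+)$ with
$\tn{f_\tau-\TT_\tau f}_s\le C_s\tau e^{-(\beta-\lambda)\tau}$. Letting $s$ increase
sufficiently slowly with $\tau$ gives a dressing. If $f$ is real, take real parts.
\end{proof}

\section{Classical theory on the dynamical background}\label{sec:classical}

\subsection{Boundedness modulo gauge}

In this subsection each field belongs to a family, indexed by an arbitrary set.
Each member is smooth on $[0,T]\times Z$, where the integer $T$ may depend on the
member, and the constants in $O(e^{at})$ are common to the family. The lateral
boundary is spacelike, so wave equations can be solved forwards without boundary
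conditions.

\begin{lem}\label{lem:apriori}
There is an $a>0$ such that $u=O(e^{at})$ whenever $Pu=O(1)$ and the Cauchy data of
$u$ at $t=0$ are $O(1)$.
\end{lem}

The point is that one exponent serves for all derivatives. The proof is in
Appendix~\ref{app:energy}. The next lemma will lower the exponent.

\begin{lem}\label{lem:step}
Suppose $\gamma=O(e^{at})$ and $L_0\gamma=O(e^{a't})$, with $0\le a'<a$. Then, on
$[0,T-1]\times Z$,
\[
\gamma=K_0w+\sum_lb_l(t)\gamma_l+O(e^{a't}),
\]
where $b_l(0)=0$, $\dot b_l=O(e^{a't})$, and $w=O(e^{a''t})$ for every
$a''>\max(a,\lambda)$.
\end{lem}

\begin{proof}
We first cut $F=L_0\gamma$ into divergence-free pieces. For $0\le j\le T-1$ the field
$\dv_0(\chi_jF)$ is supported in $j\le t\le j+1$. Extend it into $\inte Z'$ by a fixed
extension operator, and modify it outside $Z$ so that it annihilates the Killing
fields. After translation by $-j$ and multiplication by $e^{-a'j}$, these fields form
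a bounded set. By Lemma~\ref{lem:korn}(b) and (F2) there are $e_j=O(e^{a'j})$,
supported in $j\le t\le j+1$, such that $F_j^+=\chi_jF-e_j$ is divergence-free over
$Z$. For $0\le j\le T-2$ put $F_j=F_j^+-F_{j+1}^+$, which is supported in
$j\le t\le j+2$. Put also $F_{-1}=F-F_0^+$, which vanishes for $t\ge1$. Then
$F=\sum_{j\ge-1}F_j$ for $t\le T-1$.

For $j\ge0$ let $u_j$ be the retarded solution of $P_0\overline{u_j}=-2F_j$ on
$[0,\infty)\times Z$. By~\eqref{eq:identities} it is in de Donder gauge and
$L_0u_j=F_j$. Put $\gamma-\sum_{j\ge0}u_j$ into de Donder gauge, using a gauge vector
with zero data at $t=0$. The result solves $P_0\overline u=-2F_{-1}$ for $t\le T-1$,
and so extends to a solution $u_{-1}$ of $L_0u_{-1}=F_{-1}$ on $[0,\infty)\times Z$.

The fields $e^{-a'j}\TT_{-j-2}u_j$ form a bounded set of solutions in
$C^\infty([0,\infty)\times Z)$. Stability says that
$(w,b,v)\mapsto K_0w+\sum b_l\gamma_l+v$ maps a Fr\'echet space onto the space of
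solutions, where $v$ ranges over the solutions that are $O(e^{-\alpha t})$. By (F2)
there are $w_j$ and $b_{lj}=O(e^{a'j})$ such that
\[
u_j-K_0(\chi_{j+2}w_j)=\chi_{j+2}\sum_lb_{lj}\gamma_l+O(e^{a'j-\alpha(t-j)}),
\]
with all terms supported in $t\ge j$. Summing over $j$ gives the decomposition, with
$b_l=\sum_j\chi_{j+2}b_{lj}$. It implies $K_0w=O(e^{at})$. After subtraction of a
Killing field, Lemmas~\ref{lem:korn} and~\ref{lem:growth} give the bound on $w$.
\end{proof}

\begin{prp}\label{prp:forward}
There is an integer $n_0$ with the following property. If $L\gamma=O(1)$ on
$[0,T]\times Z$ and $\gamma=O(1)$ on $[0,1]\times Z$, then on $[0,T-n_0]\times Z$
\begin{equation}\label{eq:forward}
\gamma=Kw+\sum_lb_l(t)\gamma_l+O(1),\qquad b_l(0)=0,\quad\dot b_l=O(1).
\end{equation}
\end{prp}

\begin{proof}
Let $\delta=(\beta-\lambda)/2$. By passing to de Donder gauge for $g$ and using
Lemma~\ref{lem:apriori}, we may assume $\gamma=O(e^{at})$ with $a\ge\delta$. Then
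$L_0\gamma=O(e^{a't})$ with $a'=\max(a-\beta,0)$. For the field $w$ of
Lemma~\ref{lem:step},
\[
(K-K_0)w=O\big(e^{(\max(a,\lambda)+\delta-\beta)t}\big)=O(e^{(a-\delta)t}).
\]
So $\gamma-Kw$ satisfies the same assumptions, with $T-1$ in place of $T$ and
$\max(a-\delta,\delta)$ in place of $a$. After a fixed number of steps $a=\delta$.
Then $a'=0$ and $(K-K_0)w=O(1)$, so one more step gives~\eqref{eq:forward}.
\end{proof}

\subsection{Potentials}

From now on, potentials on $M$ are required to be supported in $\{t\le n\}\times Z_c$
for some $n$ and some $c<1$. For $j\ge0$ let $k_{lj}=(\chi_0-\chi_j)k_l$, so that
$L_0k_{lj}=q_l-\TT_jq_l$. Define
\[
\|h\|_{*,s}=\inf\Big\{\sum_{l,j}|c_{lj}|
+\tn{h-\textstyle\sum_{l,j}c_{lj}k_{lj}}_{-s}\Big\},
\]
the infimum being over finitely supported families of constants.

\begin{prp}\label{prp:potential}
For each $s\ge0$ there are $s'\ge s$ and $C$ such that every $f\in\FF(M_+)$ has a
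potential $h$ with
\[
\tn{h+\textstyle\sum_{l,j}c_{lj}k_{lj}}_{-s'}\le C\tn{f}_{-s},\qquad
c_{lj}=\pr{\psi_jf}{\gamma_l}.
\]
In particular $\|h\|_{*,s'}\le C'\tn{f}_{-s}$.
\end{prp}

\begin{proof}
Normalize $\tn{f}_{-s}=1$, so that $\sum|c_{lj}|\le C$. Let $f$ be supported in
$t\le n$, and put $\tilde f=f+\sum c_{lj}Lk_{lj}$. We claim that there is an integer
$m$, independent of $f$ and $n$, such that for all smooth $\gamma$
\begin{equation}\label{eq:dual}
|\pr{\tilde f}{\gamma}|\le m\big(\|\gamma\|_{C^m([0,1]\times Z)}
+\|L\gamma\|_{C^m([0,n+n_0]\times Z)}\big).
\end{equation}
Otherwise there are, for each $m$, choices of $f$, $n$ and $\gamma$ for which the
bracket is at most $1$ and the left side is at least $m$. This family satisfies the
hypotheses of Proposition~\ref{prp:forward}, since for each order of
differentiation all but finitely many members are bounded by $1$. As $\tilde f$ is
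divergence-free, we may drop $Kw$ from~\eqref{eq:forward}. Then
\begin{align*}
\pr{f}{\gamma}&=\sum_{l,j}c_{lj}b_l(j)+O(1),\\
\pr{Lk_{lj}}{\gamma}&=\pr{q_l-\TT_jq_l+(L-L_0)k_{lj}}{\gamma}=-b_l(j)+O(1).
\end{align*}
Thus $\pr{\tilde f}{\gamma}$ is bounded, a contradiction.

By~\eqref{eq:dual} and the Hahn--Banach theorem, $\tilde f=f_1+Lh_1$. Here $f_1$ and
$h_1$ are sums of derivatives, of order at most $m$, of measures of bounded total
mass on $[0,1]\times Z$ and $[0,n+n_0]\times Z$ respectively. Hence
$\|f_1\|_{H^{-m-3}}+\tn{h_1}_{-m-3}\le C$. Approximate $h_1$ in $H^{-m-3}$ by fields
$h_\epsilon\in C_0^\infty((0,n+n_0)\times\inte Z)$. Then
$\tilde f-Lh_\epsilon\in\FF(M)$, and
\[
h=-\sum c_{lj}k_{lj}+h_\epsilon+G^-(\tilde f-Lh_\epsilon)
\]
is a potential of $f$. As $\epsilon\to0$, the last term converges in
$\tn{\cdot}_{-m-5}$ to $G^-f_1$, which vanishes for $t>1$ and has bounded norm. The
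estimate follows for small $\epsilon$, with $s'=\max(s,m+5)$.
\end{proof}

\section{Quantum theory}\label{sec:quantum}

\subsection{A formula for the two-point function}

Let $n$ be the future unit normal of the slices $t=\text{const}$ for $g_0$. Fix
$\epsilon>0$ so that the covectors with $|\xi(n)|\le3\epsilon|\xi|$ are spacelike for
$g_0$, and hence for $g$. Let $Q$ be a scalar pseudodifferential operator of order
zero, commuting with time translations, whose symbol modulo $S^{-\infty}$ is $1$ for
$\xi(n)\ge\epsilon|\xi|$ and $0$ for $\xi(n)\le-\epsilon|\xi|$. The operators in the
next lemma are needed only near $[1,\infty)\times Z$. Their symbol estimates are
uniform in $t$, and their kernels are supported as close to the diagonal as we
please.

\begin{lem}\label{lem:Q}
There are operators $Q_1,Q_2$ of order zero, microlocally equal to $1$ near $\NN^+$
and to $0$ near $\NN^-$, such that $R=LQ_1-Q_2L$ is smoothing. The operators
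$Q_{1,0},Q_{2,0},R_0$ for $g_0$ commute with time translations. The symbols of
$Q_i-Q_{i,0}$ and the kernel of $R-R_0$ are $O(e^{-\beta t/2})$ in every seminorm.
\end{lem}

\begin{proof}
Let $P^{-1}$ be a microlocal parametrix of $P$ in the cone
$|\xi(n)|<2\epsilon|\xi|$, and put $\GG f=-2\overline{P^{-1}f}$. Microlocally in
this cone, \eqref{eq:identities} gives
\[
L\GG f=f-\overline{K\dv P^{-1}f},\qquad(\Box+\Lambda)\dv P^{-1}L=\dv L=0 .
\]
As $\Box+\Lambda$ is elliptic there, $L-L\GG L$ is smoothing in the cone. Set
\[
Q_1=Q-\GG[L,Q],\qquad Q_2=Q+[L\GG,Q].
\]
Direct expansion gives $R=[L-L\GG L,Q]$. Commutators with $Q$ are microsupported in
$|\xi(n)|\le\epsilon|\xi|$. So $R$ is smoothing, and $Q_i$ agrees with $Q$ near the
null cone.

Construct the parametrices for $g$ and $g_0$ by the same asymptotic summation. Then
all the operators above differ from their stationary counterparts by
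$O(e^{-\beta t})$ in symbol classes of finite order. Both $R$ and $R_0$ are
uniformly smoothing, so interpolation gives the last statement.
\end{proof}

The next lemma contains the cancellation that keeps the fluctuations of the mass
and angular momentum bounded.

\begin{lem}\label{lem:R}
For every $s\ge0$, $|\pr{\chi_2Rh}{h'}|\le C_s\|h\|_{*,s}\|h'\|_{*,s}$.
\end{lem}

\begin{proof}
Since $R$ is uniformly smoothing and the $k_{lj}$ are uniformly bounded, it suffices
to bound $\pr{\chi_2Rk_{lj}}{k_{l'j'}}$ independently of $j$ and $j'$. The
contribution of $R-R_0$ is bounded by Lemma~\ref{lem:Q}. The contribution of $R_0$ is
\[
\min(j,j')\int_{\RR^3}(R_0k_l)\cdot k_{l'}+O(1).
\]
Now $R_0k_l=L_0Q_{1,0}k_l$, and $Q_{1,0}k_l$ is stationary with compact spatial
support. On such fields $L_0$ is symmetric for the integral over $\RR^3$. Since
$L_0k_{l'}=0$, the integral vanishes.
\end{proof}

Fix a Hadamard state $\omega$ on $\WW(M)$. The size of a potential at early times is
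measured by $|h|_s=\|(\chi_0-\chi_4)h\|_{H^{-s}}\le C_s\|h\|_{*,s}$.

\begin{prp}\label{prp:formula}
Let $h,h'$ be potentials of $f,f'\in\FF(M_+)$. Then
\begin{equation}\label{eq:formula}
\omega_2(f,f')=i\pr{Q_2f}{h'}-i\pr{f'}{Q_1h}+i\pr{\chi_2Rh}{h'}+S(h,h'),
\end{equation}
where $|S(h,h')|\le C_s|h|_s|h'|_s$ for every $s$. Moreover $f\sim f_++f_-$ with
$f_\pm\in\FF(M)$, and for every $s$ and every $u\in\FF(M)$,
\begin{equation}\label{eq:small}
\|\Phi(f_+)\Psi\|+\|\Phi(f_-^*)\Psi\|\le C_s|h|_s,\qquad
|\omega_2(u,f)|+|\omega_2(f,u)|\le C_{s,u}|h|_s .
\end{equation}
\end{prp}

\begin{proof}
We have $f\sim f-L(\chi_2h)=-[L,\chi_2]h$, which is supported in $2\le t\le3$. As
$\varpi(u,\cdot)$ and $\varpi(\cdot,u)$ are smooth, the second estimate
in~\eqref{eq:small} follows. Let $\Pi=1-V\dv$ be the projection for
$(1,4)\times\inte Z'$, and put
\[
f_+=-\Pi[L,\chi_2]Q_1h,\qquad f_-=-\Pi[L,\chi_2](1-Q_1)h .
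\]
Then $f_++f_-=-[L,\chi_2]h$. The map $h\mapsto f_\pm$ is pseudodifferential, has a
compactly supported kernel and is smoothing near $\NN^\mp$. Its transpose is
smoothing near $\NN^\pm$. By the Hadamard condition, $\varpi(\cdot,f_+)$ and
$\varpi(f_-,\cdot)$ are obtained from $h$ by operators with smooth kernels. Applied
to $\varpi(f_+^*,f_+)$ and $\varpi(f_-,f_-^*)$, this gives the first estimate
in~\eqref{eq:small}.

The commutation relation gives
\[
\omega_2(f,f')=i\sigma(f_+,f')+\omega_2(f',f_+)+\omega_2(f_-,f').
\]
On replacing $f'$ by $-[L,\chi_2]h'$, we see that the last two terms obey the bound
required of $S$. Since $f_+$ is supported at earlier times than $f'$, we have
$\sigma(f_+,f')=\pr{f_+}{h'}$. Next, $Q_2f$ vanishes for $t\le3$, so
\[
\dv[L,\chi_2]Q_1h=-[\dv,\chi_2]LQ_1h=-[\dv,\chi_2]Rh .
\]
The part of $\pr{f_+}{h'}$ that contains $V$ can therefore also be included in $S$.
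What remains is
\[
-\pr{[L,\chi_2]Q_1h}{h'}=\pr{\chi_2(Q_2f+Rh)}{h'}-\pr{f'}{\chi_2Q_1h},
\]
and $\chi_2=1$ on the supports of $Q_2f$ and $f'$.
\end{proof}

Combining~\eqref{eq:formula} with Lemma~\ref{lem:R} and the case $s=0$ of
Proposition~\ref{prp:potential}, we obtain $s_1$ and $C$ such that
\begin{equation}\label{eq:uniform}
\|\Phi(f)\Psi\|\le C\tn{f}_{s_1}\qquad(f\in\FF(M_+)).
\end{equation}
So the fluctuations of the field are bounded uniformly in time.

\subsection{Radiative observables and charges}

Let $\FF^\circ$ consist of the $f\in\FF(N)$ with $\pr{f}{\gamma_l}=0$ for all $l$. An
\emph{approximating sequence} for $f\in\FF^\circ$ is a sequence
$h_n\in C_0^\infty(N)$ such that, for some $s$,
\[
\sup_n\tn{h_n}_{-s}<\infty,\qquad\tn{f-L_0h_n}_{-s}\to0 .
\]
To see that one exists, apply Proposition~\ref{prp:potential} to $g_0$ and $\TT_nf$.
As $\sum_jc_{lj}=0$, the sum $\sum c_{lj}k_{lj}$ is a translate of a fixed test
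field. So $\tn{h}_{-s'}$ is bounded independently of $n$. For large $n$ there is
therefore a $j$ with $2\le j\le n/2$ and $\tn{[L_0,\chi_j]h}_{-s'-1}\le C/n$. Take
$h_n=\TT_{-n}(\chi_jh)$.

\begin{lem}\label{lem:radiative}
Let $f,f'\in\FF^\circ$ have approximating sequences $h_n,h_n'$ and dressings
$f_\tau,f'_\tau$. Put
\[
I_n=i\pr{Q_{2,0}f}{h_n'}-i\pr{f'}{Q_{1,0}h_n}+i\pr{R_0h_n}{h_n'}.
\]
Then $\lim_nI_n$ and $\lim_\tau\omega_2(f_\tau,f'_\tau)$ exist and are equal. Their
common value $\oU_2(f,f')$ depends only on $g_0$, $f$ and $f'$, and
$\oU_2(\TT_\theta f,f')\to0$ as $|\theta|\to\infty$. Moreover, for some $s'$, the
$f_\tau$ have potentials $h_\tau$ with $|h_\tau|_{s'}\to0$.
\end{lem}

\begin{proof}
Let $\epsilon_n=\tn{f-L_0h_n}_{-s}+\tn{f'-L_0h'_n}_{-s}$. For fixed $n$ and large
$\tau$, the tensor $f_\tau-L\TT_\tau h_n$ belongs to $\FF(M_+)$ and its
$\tn{\cdot}_{-s}$ norm is at most $C\epsilon_n+o(1)$. By
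Proposition~\ref{prp:potential}, $f_\tau$ has a potential $\TT_\tau h_n+\tilde h$ with
$\|\tilde h\|_{*,s'}\le C\epsilon_n+o(1)$. The first summand vanishes at early times,
so letting $n$ increase slowly with $\tau$ proves the last assertion.

Insert this potential and the corresponding one for $f'_\tau$
into~\eqref{eq:formula}. By Lemma~\ref{lem:R}, the terms containing $\tilde h$ or
$\tilde h'$ are at most $C\epsilon_n+o(1)$, with $C$ independent of $n$. The other
terms tend to $I_n$, by Lemma~\ref{lem:Q}. Hence
\[
\limsup_{\tau\to\infty}|\omega_2(f_\tau,f'_\tau)-I_n|\le C\epsilon_n ,
\]
so both limits exist and agree. One of them is independent of $g$, $\omega$ and the
dressings, and the other of the approximating sequences. The bound
$|\oU_2(f,f')-I_n|\le C\epsilon_n$ is uniform when $f$ and $h_n$ are translated by
$\theta$, and then $I_n=0$ for fixed $n$ and large $|\theta|$. This proves the decay.
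\end{proof}

Since $\WW(N')$ has a Hadamard state, the lemma defines $\oU_2$ on $\FF^\circ$ for
every stable end state.

\begin{lem}\label{lem:charges}
Let $z_{l,\tau}$ be real dressings of the $q_l$, and put
$z_\tau(c)=\sum c_lz_{l,\tau}$ for $c\in\RR^d$. There are commuting self-adjoint
operators $B_l$ such that $W(z_\tau(c))\to\exp(i\sum c_lB_l)$ strongly and
$\Phi(z_{l,\tau})\Psi\to B_l\Psi$.
\end{lem}

\begin{proof}
For $\tau\ge\tau_0$ we have
$L_0((\chi_\tau-\chi_{\tau_0})k_l)=\TT_\tau q_l-\TT_{\tau_0}q_l$. Therefore
\[
\tn{z_{l,\tau}-z_{l,\tau_0}-L((\chi_\tau-\chi_{\tau_0})k_l)}_{s_1}\le\epsilon(\tau_0),
\]
where $\epsilon(\tau_0)\to0$ as $\tau_0\to\infty$. By~\eqref{eq:uniform}, the vectors
$\Phi(z_{l,\tau})\Psi$ converge.

By Proposition~\ref{prp:potential}, $z_{l,\tau}$ has a potential that is the sum of a
fixed potential of $z_{l,\tau_0}$, the field $(\chi_\tau-\chi_{\tau_0})k_l$, and a
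field of $\|\cdot\|_{*,s'}$ norm at most $C\epsilon(\tau_0)$. So~\eqref{eq:sigma}
gives, as $\tau\to\infty$,
\[
\sigma(z_{l,\tau},z_{l',\tau})=\pr{q_l}{(\chi-1)k_{l'}}-\pr{q_{l'}}{(\chi-1)k_l}
+O(\epsilon(\tau_0))+o(1).
\]
The explicit terms equal $\sigma_0(q_l,q_{l'})$, which vanishes
by~\eqref{eq:central}. Thus $\sigma(z_{l,\tau},z_{l',\tau})\to0$.

For real $z,z',u$, the Weyl relations and
$|\sigma(u,z)|\le2\|\Phi(u)\Psi\|\,\|\Phi(z)\Psi\|$ give
\[
\|(W(z)-W(z'))W(u)\Psi\|\le
\big(1+\|\Phi(z)\Psi\|+2\|\Phi(u)\Psi\|\big)\|\Phi(z-z')\Psi\| .
\]
Hence $W(z_\tau(c))$ has a strong limit $U(c)$, which is strongly continuous in $c$.
By the previous paragraph $U(c)U(c')=U(c+c')$. The $B_l$ are the generators of this
unitary group. The last claim follows by passing to the limit in
$W(sz)\Psi-\Psi=i\int_0^sW(s'z)\Phi(z)\Psi\,ds'$, with $z=z_{l,\tau}$.
\end{proof}

To treat states that are not quasifree we derive a differential equation for the
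characteristic function, as in Stein's approach to the central limit
theorem~\cite{Stein}.

\begin{lem}\label{lem:gauss}
Let $f,y\in\FF(M)$ be real, with $f\sim a+a^*$ for some $a\in\FF(M)$. Then
\[
\big|\omega(W(y+f))-e^{-\re\omega_2(f,y)-\omega_2(f,f)/2}\,\omega(W(y))\big|
\le C\|\Phi(a)\Psi\|,
\]
where $C$ depends only on upper bounds for $\omega_2(f,f)$ and $\omega_2(y,y)$.
\end{lem}

\begin{proof}
Let $u=y+sf$, $\varphi(s)=\omega(W(u))$ and $\epsilon=\|\Phi(a)\Psi\|$. The Weyl
operators preserve the common domain of the fields, and on that domain
$[\Phi(a),W(u)]=-\sigma(a,u)W(u)$. From $W(u+s'f)=W(s'f/2)W(u)W(s'f/2)$ we get
\[
\varphi'(s)=\tfrac i2\big(\Psi,(\Phi(f)W(u)+W(u)\Phi(f))\Psi\big)
=-\tfrac i2\sigma(a-a^*,u)\varphi(s)+O(\epsilon),
\]
by moving $\Phi(a)$ to the right and $\Phi(a^*)$ to the left. In the same way
$2\re\omega_2(f,u)=i\sigma(a-a^*,u)+O(\epsilon\|\Phi(u)\Psi\|)$. So
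$\varphi'=-\re\omega_2(f,y+sf)\,\varphi+O(\epsilon)$ on $[0,1]$, and the result
follows by integration.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

For $f\in\FF(N)$ put $c_l=\pr{f}{\gamma_l}$ and $f^\circ=f-\sum c_lq_l\in\FF^\circ$.
Define $\oU_2(f,f')=\oU_2(f^\circ,f'^\circ)$. If $f_\tau$ is a dressing of $f$ and
$z_\tau=\sum c_lz_{l,\tau}$, then $f^\circ_\tau=f_\tau-z_\tau$ is a dressing of
$f^\circ$.

\emph{Two-point functions.} By Lemma~\ref{lem:radiative} and~\eqref{eq:small},
$\omega_2(f_\tau^\circ,u)$ and $\omega_2(u,f^\circ_\tau)$ tend to zero for fixed $u$.
By~\eqref{eq:uniform} and the convergence of $\Phi(z_{l,\tau})\Psi$, the same is true
with $z_{l,\tau}$ in place of $u$. Part (iii) now follows from
Lemmas~\ref{lem:radiative} and~\ref{lem:charges}.

\emph{Weyl operators.} Let $f$ and $f_\tau$ be real. Decompose
$f_\tau^\circ\sim f_++f_-$ as in Proposition~\ref{prp:formula}, using the potentials
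$h_\tau$ of Lemma~\ref{lem:radiative}. With $a_\tau=(f_++f_-^*)/2$ we have
$f^\circ_\tau\sim a_\tau+a_\tau^*$ and $\Phi(a_\tau)\Psi\to0$. For fixed real
$u,v\in\FF(M)$, apply Lemma~\ref{lem:gauss} to $f_\tau^\circ$ and
$y_\tau=z_\tau+v-u$. Since $\omega_2(f^\circ_\tau,y_\tau)\to0$,
\[
\omega(W(y_\tau+f^\circ_\tau))-e^{-\oU_2(f,f)/2}\omega(W(y_\tau))\longrightarrow0 .
\]
Also $\sigma(f_\tau^\circ,u)$ and $\sigma(f_\tau^\circ,v)$ tend to zero. By the Weyl
relations, the matrix element of $W(f_\tau)-e^{-\oU_2(f,f)/2}W(z_\tau)$ between
$W(u)\Psi$ and $W(v)\Psi$ tends to zero. These vectors are total, so
Lemma~\ref{lem:charges} gives (ii).

\emph{The state $\oU$.} Now take $g=g_0$, $f_\tau=\TT_\tau f$ and a Hadamard state
$\omega$ on $\WW(N')$. As a limit of translates of $\omega_2$, the form $\oU_2$ on
$\FF^\circ$ is positive and translation invariant, respects $\sim$, and has
commutator $i\sigma_0$. These properties extend to $\FF(N)$, by~\eqref{eq:central}
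and $\TT_\theta q_l\sim q_l$. So $\oU_2$ defines an invariant quasifree state.

It remains to prove the Hadamard property. Let $f,f'$ be supported in a fixed
compact subset of $N$, and choose the origin of $t$ so that this set lies in $M_+$.
For integers $\tau\ge0$, let $h,h'$ be the potentials of $\TT_\tau f,\TT_\tau f'$ given
by Proposition~\ref{prp:potential}. Then $\TT_{-\tau}h,\TT_{-\tau}h'$ are potentials of
$f,f'$, with the same bounds in $\|\cdot\|_{*,s'}$ up to a constant. The first two
terms of~\eqref{eq:formula} are the same for both pairs. Hence
\[
|\omega_2(\TT_\tau f,\TT_\tau f')-\omega_2(f,f')|
\le C_s\|f\|_{H^{-s}}\|f'\|_{H^{-s}}
\]
for every $s$, uniformly in $\tau$. By (iii), $\oU_2-\omega_2$ obeys the same bounds.
Composing it in each argument with the projection $\Pi$ of $N$ gives a smooth kernel
whose restriction to $\FF(N)\times\FF(N)$ is $\oU_2-\omega_2$. So $\oU$ is
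Hadamard.\qed

\section{The limit state}\label{sec:limit}

\subsection{Horizon temperatures}

Let $\iota$ be the isometry of $D$ that reverses the Boyer--Lindquist (or static)
coordinates $\tilde t$ and $\tilde\phi$. Near the $j$th horizon let $x$ be a positive
multiple of $-\rho$. Modulo functions of $r$ that are smooth at $x=0$, we have
$t=\tilde t+(2\kappa_j)^{-1}\log x$ and $\phi-\Omega_jt=\tilde\phi-\Omega_j\tilde t$.
Therefore, modulo such functions,
\begin{equation}\label{eq:reflection}
-t\circ\iota=s:=t-\kappa_j^{-1}\log x,\qquad
(\phi-\Omega_jt)\circ\iota=-(\phi-\Omega_jt).
\end{equation}
We may assume $\alpha<\min_j\kappa_j$.

Let $f=\partial_tf_1$, where $f_1\in\FF(N)$ is supported in $D$ and
$\pounds_{\partial_\phi}f_1=-imf_1$. Then $f\in\FF^\circ$. Apply stability to the
retarded solution with source $\iota^*f_1$. Differentiate in $t$, which removes the
$\gamma_l$, and subtract the gauge term after cutting off its vector field at early
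times. Reflecting back, and projecting onto azimuthal number $m$, we obtain a
solution of $L_0h=f$ in $D$ such that $\iota^*h$ is smooth up to the future horizons,
vanishes at early times and is $O(e^{-\alpha t})$. By~\eqref{eq:reflection}, $h$
vanishes near each point of the future horizons. Extended by zero, it is a potential
of $f$ on $N$.

Scale $x$ so that the collars $0<x\le1$ are disjoint from each other and from
$\supp f$. Let $\zeta_j(x)$ equal $1$ for $x\le\frac12$ and be supported in $x<1$.
Define $\Gamma_j$ by
\begin{equation}\label{eq:flux}
i\pr{[L_0,\zeta_j]\TT_{-\theta}h}{h^*}=\int e^{i\nu\theta}\,\Gamma_j(\nu)\,d\nu .
\end{equation}
The left side is smooth and decays exponentially in $\theta$. The function
$\Gamma_j(\nu)$ is the symplectic flux, at frequency $\nu$, of the advanced solution
through a cylinder adjacent to the $j$th horizon. It is a classical quantity, which
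contains the greybody factor for waves coming from that horizon.

\begin{thm}\label{thm:thermal}
For $f$ as above,
\begin{align}
i\sigma_0(\TT_{-\theta}f,f^*)&=\int e^{i\nu\theta}\sum_j\Gamma_j(\nu)\,d\nu,
\label{eq:commutator}\\
\oU_2(\TT_{-\theta}f,f^*)&=\int e^{i\nu\theta}\sum_j
\frac{\Gamma_j(\nu)}{1-e^{-2\pi(\nu-m\Omega_j)/\kappa_j}}\,d\nu .\label{eq:planck}
\end{align}
\end{thm}

So the $j$th horizon emits gravitons at temperature $\kappa_j/2\pi$ and angular
velocity $\Omega_j$, as in Unruh's definition of his state~\cite{Unruh}. The time
derivative in $f$ only multiplies the spectral measure of $f_1$ by $\nu^2$. For
de Sitter space, \eqref{eq:planck} is the KMS condition at temperature $H/2\pi$. The
central computation below is a time-domain form of the argument of Damour and
Ruffini~\cite{DR}.

\begin{proof}
\emph{Step 1: fluxes.} Let $u$ solve $L_0u=0$ in the $j$th collar and be $O(1)$ on
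$\supp d\zeta_j$. Since $\chi_{-n}h^*$ has compact support in $D$,
\begin{equation}\label{eq:fluxlimit}
\pr{[L_0,\chi_{-n}]h^*}{\zeta_ju}=\pr{[L_0,\zeta_j]u}{\chi_{-n}h^*}
\longrightarrow\pr{[L_0,\zeta_j]u}{h^*}\qquad(n\to\infty).
\end{equation}
By~\eqref{eq:sigma},
$\sigma_0(\TT_{-\theta}f,f^*)=\pr{[L_0,\chi_{-n}]h^*}{\TT_{-\theta}h}$ for large $n$.
As $(1-\sum\zeta_j)h=O(e^{\alpha t})$ for $t\to-\infty$, we
obtain~\eqref{eq:commutator}.

\emph{Step 2: reduction.} Apply
$\prod_j\pounds_{\ell_j}(\pounds_{\ell_j}+\kappa_j)$ to $f$ and $h$. This multiplies
the spectral measure of the left side of~\eqref{eq:planck}, and each $\Gamma_j$, by
one polynomial whose only real zeros are the $m\Omega_j$. The spectral measure has no
atoms, by the decay in Lemma~\ref{lem:radiative}. It therefore suffices to
prove~\eqref{eq:planck} after applying this operator, as we now assume.

Fix a horizon and drop the index $j$. Use coordinates $(t,x,y)$, where $y\in S^2$ has
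azimuth $\phi-\Omega t$, so that $\ell=\partial_t$. By~\eqref{eq:reflection}, $h$ is
smooth up to $x=0$ in the coordinates $(s,x,y)$, and $ds=dt-dx/(\kappa x)$. So the
components of $\zeta h$ in the coordinates $(t,x,y)$ have the form $x^{-2}F(s,x,y)$.
Here $F$ is smooth for $x\ge0$, vanishes for $x\ge1$ and for large $s$, and is
$O(e^{\alpha s})$. It is the image under $\partial_s(\partial_s+\kappa)$ of another
such function, so
\begin{equation}\label{eq:moments}
\int F\,ds=\int e^{\kappa s}F\,ds=0\qquad\text{for all }x,y .
\end{equation}

\emph{Step 3: weak decay.} Let $A(s,x)$ be smooth for $0\le x\le1$, zero for large
$s$, $O(e^{\alpha s})$ and subject to~\eqref{eq:moments}. Then
\begin{equation}\label{eq:weak}
\int_0^1x^{-2}A(t-\kappa^{-1}\log x,x)\,dx=O(e^{\alpha t})\qquad(t\to-\infty).
\end{equation}
Indeed, write $A=A_0(s)+xA_1(s)+O(x^2e^{\alpha s})$. The first two terms contribute
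$\kappa e^{-\kappa t}\int_t^\infty e^{\kappa s}A_0\,ds$ and
$\kappa\int_t^\infty A_1\,ds$, which are $O(e^{\alpha t})$ by~\eqref{eq:moments}. The
third contributes $O(e^{\alpha t})$ because $\alpha<\kappa$.

Apply~\eqref{eq:weak} to $F$ times a $C^2$ function of $x$. It follows that $\zeta h$
and all its derivatives in $t$ and $y$ are bounded by $Ce^{\alpha t}$ in
$H^{-3}(\RR_x)$. In particular $\chi_{-n}h$ is an approximating sequence for $f$.
Lemma~\ref{lem:radiative} and $L_0Q_{1,0}=Q_{2,0}L_0+R_0$ now give
\begin{equation}\label{eq:slice}
\oU_2(\TT_{-\theta}f,f^*)=\lim_{n\to\infty}
i\pr{[L_0,\chi_{-n}]h^*}{\TT_{-\theta}Q_{1,0}h}.
\end{equation}

\emph{Step 4: the frequency splitting.} By Step 3, $h$ is $O(e^{\alpha t})$ in
$C^\infty$ microlocally away from the conormal bundles of the horizons. A conormal
covector $\xi_x\,dx$ lies in $\NN^+$ if $\xi_x<0$ and in $\NN^-$ if $\xi_x>0$. Near
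these covectors $Q_{1,0}$ therefore agrees microlocally with $\frac12(1-i\mathcal H)$,
where
\[
\mathcal Hu(x)=\frac1\pi\pv\int\frac{u(x')}{x-x'}\,dx'
\]
is the Hilbert transform.\footnote{The operator $\mathcal H$ becomes
pseudodifferential in all the variables after composition with a microlocal cutoff
to $\xi_x\ne0$~\cite[Thm~18.1.35]{Hormander}.} So
$Q_{1,0}h=\frac12(1-i\mathcal H)(\zeta h)+O(e^{\alpha t})$ in each collar, and
$Q_{1,0}h=O(e^{\alpha t})$ away from the horizons.

Let $0<x<1$ and $s'=t-\kappa^{-1}\log x'$. Suppressing $y$, we have
\[
\pi\mathcal H(\zeta h)=\pv\int_0^\infty\frac{F(s',x)}{x'^2(x-x')}\,dx'
+\int_0^\infty\frac{F(s',x')-F(s',x)}{x-x'}\,\frac{dx'}{x'^2}.
\]
The difference quotient is smooth and satisfies~\eqref{eq:moments}. By~\eqref{eq:weak}
for $x'\le1$, and directly for $x'\ge1$, the second integral is $O(e^{\alpha t})$
with all derivatives, up to $x=0$. In the first integral substitute
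$x'=xe^{-\kappa\theta'}$. It becomes
\[
\kappa x^{-2}\pv\int\Big(e^{\kappa\theta'}+\tfrac12
+\tfrac12\coth\tfrac{\kappa\theta'}2\Big)F(s+\theta',x)\,d\theta',
\]
and only the last term survives, by~\eqref{eq:moments}. We conclude that
$Q_{1,0}h=\sum_j\zeta_jv_j+O(e^{\alpha t})$ in $D$, with an error smooth up to the
horizons, where
\[
v_j=\frac h2-\frac{i\kappa_j}{4\pi}\pv\int\coth\frac{\kappa_j\theta'}2\;
e^{-im\Omega_j\theta'}\,\TT_{-\theta'}h\,d\theta' .
\]

The error extends across the horizons with the same bounds, and
$[L_0,\chi_{-n}]h^*$ is supported in $D$ and bounded in a negative Sobolev space. So
the error does not contribute to~\eqref{eq:slice}. Applying~\eqref{eq:fluxlimit} to
$u=\TT_{-\theta}v_j$ gives
\[
\oU_2(\TT_{-\theta}f,f^*)=\sum_ji\pr{[L_0,\zeta_j]\TT_{-\theta}v_j}{h^*}.
\]
Finally use~\eqref{eq:flux}, the Fourier transform
$\pv\int\coth(\kappa\theta/2)e^{i\nu\theta}d\theta=(2\pi i/\kappa)\coth(\pi\nu/\kappa)$,
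and $\frac12(1+\coth z)=(1-e^{-2z})^{-1}$.
\end{proof}

\subsection{The de Sitter vacuum}

We now identify $\oU$ in the de Sitter case. The modes below and the invariance of
their span are due to Higuchi~\cite{Higuchi}; see also~\cite{HMM,Morrison}. We give a
short proof in the present framework. Invariance refers to the state on the
gauge-invariant observables, and not to a gauge-fixed kernel such as those studied
in~\cite{GWdS}.

\begin{prp}\label{prp:dS}
The Weyl algebra of global de Sitter space has exactly one Hadamard state invariant
under $SO_0(1,4)$. Its restriction to $N$ is $\oU$.
\end{prp}

\begin{proof}
Set $H=1$ and write the metric as $\cos^{-2}\eta\,(-d\eta^2+g_{S^3})$. Apply Moncrief's
splitting~\cite[App.~B]{FH} at $\eta=0$. Each gauge class of solutions has unique data
consisting of two divergence-free tensors on $S^3$ whose traces lie in
$\ker(\Delta+2)$. A function $u$ in this kernel obeys $D_aD_bu=-u\,(g_{S^3})_{ab}$, so
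integration by parts shows that the traces vanish. Hence each class has a unique
expansion, with rapidly decreasing coefficients, in the modes
\[
\varphi_Y=c_n\cos^{-2}\eta\,(n\cos\eta+i\sin\eta)\,e^{-in\eta}\,Y
\]
and their conjugates. Here $Y$ runs over a real orthonormal basis of
transverse-traceless tensors with $-\Delta Y=(n^2-3)Y$ and $n\ge3$, and the constants
$c_n\propto(n^3-n)^{-1/2}$ give symplectic normalization.

The bidistribution $\varpi=\sum_Y\varphi_Y\otimes\varphi_Y^*$ defines a quasifree
state. Apart from the factor $\cos^{-2}\eta\cos^{-2}\eta'$, its terms contain only the
exponentials $e^{-ij\eta+ij'\eta'}$ with $j,j'\in\{n-1,n+1\}$. So
$\xi_\eta=-\xi'_\eta\le0$ on $\WF(\varpi)$. It is also a bisolution for $P$, so each of
$\xi$ and $\xi'$ is null or zero. Hence the state is Hadamard.

Let $X$ be a Killing field. The symplectic product of $\varphi_Y$ with
$\pounds_X\varphi_{Y'}$, evaluated at time $\eta$, is a rational function of
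$z=e^{-i\eta}$, and it is constant. As $z\to0$ we have
$\cos^2\eta\,\varphi_Y=O(z^{n-1})$ and $\tan\eta=O(1)$, and the components of $X$ are
$O(z^{-1})$. The overall weight in the product is $\cos^{-2}\eta=O(z^2)$. So the
product is $O(z^{n+n'-1})$ and vanishes identically. Thus $\pounds_X$ preserves the
closed span of the $\varphi_Y$, and the state is invariant.

Let $\omega$ be any invariant Hadamard state. The kernel
$(\omega_2-\varpi)(\Pi\cdot,\Pi\cdot)$ is symmetric and has wavefront set in
$\NN^-\times\NN^+$, so it is smooth. The annihilation operator of $\varphi_Y$ is a
fixed multiple of $\Phi([L,\tilde\chi]\varphi_Y^*)$, where $\tilde\chi(\eta)$ is a
smooth step. These test tensors have $H^{-s}$ norm $O(n^{C-s})$. So the one-particle
density matrix of $\omega$ is of trace class. Its nonzero eigenspaces are
finite-dimensional unitary representations of $SO_0(1,4)$, and hence trivial ones.
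There is no $SO(4)$-invariant transverse-traceless tensor, so the density matrix is
zero. All annihilation operators therefore kill $\Psi$, and Lemma~\ref{lem:gauss}
shows that $\omega$ is the state just constructed. The last assertion is
Corollary~\ref{cor:unique}.
\end{proof}

With Proposition~\ref{prp:examples}(c), this gives a quantum cosmic no-hair theorem
with no symmetry or smallness assumption: every Hadamard state of linearized gravity
converges to the de Sitter invariant vacuum at every point of a smooth future
conformal infinity.

\appendix

\section{Proof of Proposition~\ref{prp:examples}}\label{app:examples}

\subsection{Black holes}

We use two theorems of Hintz and Vasy~\cite[Thms~1.1 and~1.2]{HV}, for smooth data on
a slice extending slightly beyond both horizons. The first states that vacuum data
close to Schwarzschild--de Sitter data in a fixed Sobolev norm have a smooth
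development on the region swept out by the slice, with $g-g_0=O(e^{-\beta t})$ for
some $\beta>0$ and some slowly rotating $g_0$. This is (b). The region is causally
convex, because a future-directed causal curve can enter it only through the initial
slice.

The second states that, for slowly rotating $g_0$, every solution of the linearized
constraints is attained by a linearized solution that differs by $O(e^{-\alpha t})$
from a derivative of the Kerr--de Sitter family with respect to its mass and angular
momentum parameters. Solutions with the same geometric data differ by a gauge
transformation. To obtain Definition~\ref{def:stable} it remains to check that the
charges~\eqref{eq:charges} pair non-degenerately with these derivatives, modulo gauge.

At zero rotation, the four charges are nonzero multiples of the variations of the mass
and of the three rotation parameters~\cite{AD,Hajian}. At small nonzero rotation, the
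two variations that tilt the axis are pure gauge. The charges of $\partial_t$ and
$\partial_\phi$ pair non-degenerately with the other two, by continuity from zero
rotation.

\subsection{De Sitter space}

Set $H=1$, $\eta=-e^{-t}$ and $z=e^{-t}y$, so that $g_0=\eta^{-2}(-d\eta^2+dz^2)$. Then
$[0,\infty)\times Z$ is a cone $\{-1\le\eta<0,\ |z|\le r_1|\eta|\}$ with $r_1>1$. Its
closure lies in the Minkowski domain of dependence of its base.

Let $C_{abc}{}^d$ be the linearized Weyl tensor of a solution $\gamma$. By the
conformal covariance of the Bianchi identity, $\eta^{-1}C_{abc}{}^d$ solves the flat
spin-two equation. Its Cartesian components solve the flat wave equation, and so are
smooth on the closed cone. In the coordinates $(t,y)$ this means $C=O(e^{-3t})$.

On de Sitter space the Killing transport connection on $T^*\oplus\bigwedge^2T^*$ is
flat. The field $\gamma$ and its antisymmetrized derivative define a one-form with
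values in this bundle, whose covariant exterior derivative is a multiple of $C$; see,
e.g.,~\cite{Khavkine}. The Poincar\'e lemma in a parallel frame gives fields $w_j$ on
$[j,j+2]\times Z$ with $\gamma-K_0w_j=O(e^{-3j})$, the constants being uniform by
translation invariance. By Lemma~\ref{lem:korn} and (G3) we may add Killing fields to
the $w_j$ successively, so that $w_{j+1}-w_j=O(e^{-3j})$ on the overlaps. A partition
of unity then gives $\gamma=K_0w+O(e^{-3t})$. This completes (a).

Near a point of a smooth future conformal infinity, a vacuum metric has the normal
form $\eta^{-2}(-d\eta^2+h_\eta)$, where $h_\eta$ is smooth up to $\eta=0$ and
$h_\eta=h_0+O(\eta^2)$~\cite{FG}. Take normal coordinates $z$ for $h_0$ at the point,
and define $(t,y)$ as above. Then $g-g_0=O(e^{-2t})$ for bounded $y$, and
$2>\lambda=1$. For large initial $t$, a future-directed causal curve that leaves the
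cone reaches $\eta=0$ within the coordinate patch and cannot return. This
proves~(c).\qed

\section{Proof of Lemma~\ref{lem:apriori}}\label{app:energy}

We first show that an end state has no exponential blueshift.

\begin{lem}\label{lem:blue}
For each $\epsilon>0$ there is a $C_\epsilon$ such that the momentum of every null
geodesic segment of $g_0$ in $\RR\times Z'$ obeys
$|\xi(t+T)|\le C_\epsilon e^{\epsilon T}|\xi(t)|$ for $T\ge0$.
\end{lem}

\begin{proof}
The derivative $d\log|\xi|/dt$ is a continuous function on the compact space of null
directions over $Z'$. If the claim fails, its average is at least $\epsilon$ along
arbitrarily long segments. A weak limit of these averages is an invariant probability
measure, carried by orbits that stay over $Z'$. By the theorems of Birkhoff and
Poincar\'e, there is a recurrent orbit along which $|\xi|\to\infty$.

Since $\xi_t$ and $\xi_\phi$ are conserved, $\xi_t/|\xi|$ and $\xi_\phi/|\xi|$ tend to
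zero, and by recurrence they vanish. By (G2) the orbit does not meet $D$. By (G1) and
recurrence it does not meet $\{\rho>0\}$. It is therefore a horizon generator, with
momentum proportional to $e^{-\kappa_jt}\ell_j$. This is a contradiction.
\end{proof}

Extend $P$ from $Z'$ to a uniformly hyperbolic operator on $[0,\infty)\times\RR^3$ with
coefficients bounded in $C^\infty$. This does not affect solutions over $Z$. Let $U$
be the evolution from time $n$ to time $n+T$ on $\mathcal E^l=H^{l+1}\times H^l$. The
energy inequality gives $\|U\|\le Ce^{C_0T}$ on $\mathcal E^0$, with $C$ and $C_0\ge0$
independent of $n$ and $T$. Let $\zeta\in C_0^\infty(\inte Z')$ equal $1$ on $Z$.

The principal symbol of $P$ is scalar, so the equation decouples into two half-wave
systems with scalar principal symbols, and Egorov's theorem
applies~\cite[Chs~VIII and~IX]{Taylor}. In the decoupled variables it gives
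\[
\langle D\rangle^l\zeta U=UA+A',
\]
where $A':\mathcal E^{l-1}\to\mathcal E^0$ is bounded and $A$ is pseudodifferential of
order $l$. The principal symbol of $A$ is the pull-back of $\zeta|\xi|^l$ by the null
geodesic flow. For fixed $l$ and $T$ all bounds are uniform in $n$.

Null geodesics ending over $\supp\zeta$ remain over $Z'$ in the past, and
$\TT_{-n}g\to g_0$. By Lemma~\ref{lem:blue} with $\epsilon=1/l$, the principal symbol
of $A$ is at most $C_le^T|\xi|^l$ for $n\ge n(l,T)$, with $C_l$ independent of $T$. By
G\aa rding's inequality,
\[
\|\zeta Uv\|_{\mathcal E^l}\le C_le^{(C_0+1)T}\|v\|_{\mathcal E^l}
+C_{l,T}\|v\|_{\mathcal E^{l-1}} .
\]
Let $e_l(t)$ be the norm of the Cauchy data of $u$ in $H^{l+1}\times H^l$ over $Z$.
Extending the data and the source from $Z$, and using Duhamel's formula, we get
\[
e_l(n+T)\le C_le^{(C_0+1)T}e_l(n)+C_{l,T}\big(e_{l-1}(n)+1\big)\qquad(n\ge n(l,T)).
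\]
Choose $T=T(l)$ with $C_l\le e^T$. Bounded time intervals are covered by the ordinary
energy inequality. Induction on $l$ now gives $e_l(t)\le C_l'e^{(C_0+3)t}$ for every
$l$. Sobolev embedding and the equation give the lemma, with $a=C_0+3$.\qed

\small
\begin{thebibliography}{99}
\setlength{\itemsep}{-1mm}

\bibitem{AD} L.~F. Abbott and S.~Deser, Stability of gravity with a cosmological
constant, \emph{Nucl. Phys. B} \textbf{195} (1982) 76--96.

\bibitem{Allen} B.~Allen, Vacuum states in de Sitter space, \emph{Phys. Rev. D}
\textbf{32} (1985) 3136--3149.

\bibitem{AG} C.~Amrouche and V.~Girault, Decomposition of vector spaces and application
to the Stokes problem in arbitrary dimension, \emph{Czechoslovak Math. J.} \textbf{44}
(1994) 109--140.

\bibitem{Bachelot} A.~Bachelot, The Hawking effect, \emph{Ann. Inst. H. Poincar\'e Phys.
Th\'eor.} \textbf{70} (1999) 41--99.

\bibitem{Borthwick} J.~Borthwick, Maximal Kerr--de Sitter spacetimes, \emph{Class.
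Quantum Grav.} \textbf{35} (2018) 215006.

\bibitem{DR} T.~Damour and R.~Ruffini, Black-hole evaporation in the
Klein--Sauter--Heisenberg--Euler formalism, \emph{Phys. Rev. D} \textbf{14} (1976)
332--334.

\bibitem{Delay} E.~Delay, Smooth compactly supported solutions of some underdetermined
elliptic PDE, with gluing applications, \emph{Comm. Partial Differential Equations}
\textbf{37} (2012) 1689--1716.

\bibitem{Drouot} A.~Drouot, A quantitative version of Hawking radiation, \emph{Ann. Henri
Poincar\'e} \textbf{18} (2017) 757--806.

\bibitem{FG} C.~Fefferman and C.~R. Graham, \emph{The ambient metric} (Princeton
University Press, 2012).

\bibitem{FH} C.~J. Fewster and D.~S. Hunt, Quantization of linearized gravity in
cosmological vacuum spacetimes, \emph{Rev. Math. Phys.} \textbf{25} (2013) 1330003,
arXiv:1203.0261.

\bibitem{FredHaag} K.~Fredenhagen and R.~Haag, On the derivation of Hawking radiation
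associated with the formation of a black hole, \emph{Commun. Math. Phys.} \textbf{127}
(1990) 273--284.

\bibitem{Friedrich} H.~Friedrich, On the existence of $n$-geodesically complete or future
complete solutions of Einstein's field equations with smooth asymptotic structure,
\emph{Commun. Math. Phys.} \textbf{107} (1986) 587--609.

\bibitem{Gerard} C.~G\'erard, Hadamard states for linearized gravity on spacetimes with
compact Cauchy surfaces, arXiv:2311.11043.

\bibitem{GMW} C.~G\'erard, M.~Molodyk and M.~Wrochna, Hadamard states for linearized
gravity on asymptotically flat spacetimes, arXiv:2610.31214.

\bibitem{GW} C.~G\'erard and M.~Wrochna, Hadamard states for the linearized Yang--Mills
equation on curved spacetime, \emph{Commun. Math. Phys.} \textbf{337} (2015) 253--320.

\bibitem{GWdS} C.~G\'erard and M.~Wrochna, IR-fixed Euclidean vacuum for linearized
gravity on de Sitter space, arXiv:2405.00866.

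\bibitem{GH} G.~W. Gibbons and S.~W. Hawking, Cosmological event horizons,
thermodynamics, and particle creation, \emph{Phys. Rev. D} \textbf{15} (1977) 2738--2751.

\bibitem{Haefner} D.~H\"afner, Creation of fermions by rotating charged black holes,
\emph{M\'em. Soc. Math. Fr.} \textbf{117} (2009).

\bibitem{HK} D.~H\"afner and C.~K.~M. Klein, The Unruh state for bosonic Teukolsky fields
on subextreme Kerr spacetimes, arXiv:2602.09796.

\bibitem{Hajian} K.~Hajian, Conserved charges and first law of thermodynamics for
Kerr--de Sitter black holes, \emph{Gen. Relativ. Gravit.} \textbf{48} (2016) 114.

\bibitem{Hawking} S.~W. Hawking, Particle creation by black holes, \emph{Commun. Math.
Phys.} \textbf{43} (1975) 199--220.

\bibitem{Higuchi} A.~Higuchi, Linearized gravity in de Sitter spacetime as a
representation of $SO(4,1)$, \emph{Class. Quantum Grav.} \textbf{8} (1991) 2005--2034.

\bibitem{HMM} A.~Higuchi, D.~Marolf and I.~A. Morrison, de Sitter invariance of the dS
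graviton vacuum, \emph{Class. Quantum Grav.} \textbf{28} (2011) 245012.

\bibitem{HPV} P.~Hintz, O.~Petersen and A.~Vasy, Conditional non-linear stability of
Kerr--de Sitter spacetimes in the full subextremal range, arXiv:2508.06620.

\bibitem{HV} P.~Hintz and A.~Vasy, The global non-linear stability of the Kerr--de Sitter
family of black holes, \emph{Acta Math.} \textbf{220} (2018) 1--206.

\bibitem{Hollands} S.~Hollands, Correlators, Feynman diagrams, and quantum no-hair in
deSitter spacetime, \emph{Commun. Math. Phys.} \textbf{319} (2013) 1--68.

\bibitem{HWZ} S.~Hollands, R.~M. Wald and J.~Zahn, Quantum instability of the Cauchy
horizon in Reissner--Nordstr\"om--deSitter spacetime, \emph{Class. Quantum Grav.}
\textbf{37} (2020) 115009.

\bibitem{Hormander} L.~H\"ormander, \emph{The analysis of linear partial differential
operators III} (Springer, 1985).

\bibitem{KW} B.~S. Kay and R.~M. Wald, Theorems on the uniqueness and thermal properties
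of stationary, nonsingular, quasifree states on spacetimes with a bifurcate Killing
horizon, \emph{Phys. Rep.} \textbf{207} (1991) 49--136.

\bibitem{Khavkine} I.~Khavkine, The Calabi complex and Killing sheaf cohomology,
\emph{J. Geom. Phys.} \textbf{113} (2017) 131--169.

\bibitem{Klein} C.~K.~M. Klein, Construction of the Unruh state for a real scalar field on
the Kerr--de Sitter spacetime, \emph{Ann. Henri Poincar\'e} \textbf{24} (2023) 2401--2442.

\bibitem{MV} R.~Meise and D.~Vogt, \emph{Introduction to functional analysis} (Oxford
University Press, 1997).

\bibitem{MTW} S.~P. Miao, N.~C. Tsamis and R.~P. Woodard, Gauging away physics,
\emph{Class. Quantum Grav.} \textbf{28} (2011) 245013.

\bibitem{Morrison} I.~A. Morrison, On cosmic hair and ``de Sitter breaking'' in linearized
quantum gravity, arXiv:1302.1860.

\bibitem{Stein} C.~Stein, A bound for the error in the normal approximation to the
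distribution of a sum of dependent random variables, in \emph{Proc. Sixth Berkeley Symp.
Math. Statist. Probab.}, Vol.~2 (1972), pp.~583--602.

\bibitem{Taylor} M.~E. Taylor, \emph{Pseudodifferential operators} (Princeton University
Press, 1981).

\bibitem{Treves} F.~Tr\`eves, \emph{Topological vector spaces, distributions and kernels}
(Academic Press, 1967).

\bibitem{Universality} \emph{Universality of the Unruh state}, arXiv:2612.17146.

\bibitem{Unruh} W.~G. Unruh, Notes on black-hole evaporation, \emph{Phys. Rev. D}
\textbf{14} (1976) 870--892.

\end{thebibliography}

\end{document}
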